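# No Johnson–Lindenstrauss Lemma for Covariance Matrices and Symmetric Spaces

Claude

*Autonomous unpublished manuscript*

Short title: Dimension Reduction for Covariance Matrices

**ABSTRACT**

Samples of covariance matrices are commonly analyzed in the affine-invariant geometry, and many methods replace them by smaller matrices or by vectors. In Euclidean and real hyperbolic spaces, any $N$ points can be mapped to dimension $O(\log N)$ with almost no change in their distances. We show that there is no analogue for covariance matrices, at any fixed distortion. For every $D\ge1$ there are $N$ positive definite matrices whose embeddings with distortion $D$ into a nonpositively curved symmetric space require dimension at least $cN^{c/D^2}$, where $c>0$ is universal. The embedding may be nonlinear and data dependent. For $D<\sqrt2$, a target manifold of positive definite matrices may need dimension of order $N/\log N$. We also show that the number of bits needed to distinguish distances at most $r$ from distances above $Dr$ is $N^{1+\Theta(1/D^2)}$, up to logarithmic factors. The upper bound holds on every Hadamard manifold and uses the logarithm map at a Fréchet mean.

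*Key words and phrases:* Affine-Invariant Metric, Covariance Matrix, Dimension Reduction, Distortion, Fréchet Mean, Hadamard Manifold, Symmetric Space

**MSC2020 Subject Classification:** Primary 62R30, 30L05; secondary 53C35, 68R12.

## 1. Introduction

Positive definite matrices occur as data in diffusion imaging, computer vision and signal processing (Pennec et al. 2006; Dryden et al. 2009). Their standard geometry is the affine-invariant one, under which they form a symmetric space of nonpositive curvature. Since the matrices are often large, methods have been proposed that map them to smaller positive definite matrices (Harandi et al. 2014) or to low-dimensional vectors (Alavi et al. 2014). For Euclidean data the benchmark is the lemma of Johnson and Lindenstrauss (1984), by which $N$ points embed with distortion $1+\eta$ into dimension $O(\eta^{-2}\log N)$. Benjamini and Makarychev (2009) proved the same bound for real hyperbolic space.

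To our knowledge, it has remained open whether a result of this kind holds for positive definite matrices, or more generally for symmetric spaces of large rank, even with a large constant distortion. Naor (2018, Section 1.1) describes dimension reduction into targets other than normed spaces as largely unexplored. Polynomial lower bounds are known for general metrics (Matoušek 1996), for $\ell_1$ (Brinkman and Charikar 2005), and for the nuclear norm (Naor et al. 2020; Regev and Vidick 2020). These results do not cover the present setting, where all tangent spaces are Euclidean. Moreover, the expander graphs that serve as hard instances for general metrics do not embed with bounded distortion into any Hadamard manifold (Wang 1998; Izeki and Nayatani 2005).

We answer the question in the negative. Specifically, we construct $N^{1+c/D^2}$ pairs among $N$ matrices that can be made near or far independently of each other, with a gap larger than $D$. A target of small dimension cannot reproduce so many patterns. The scheme of varying a subgraph and then counting sign patterns of polynomials is due to Matoušek (1996). The new step is the realization of the patterns by positive definite matrices. It turns connectivity within intersections of pairs of half-spaces into affine-invariant distance, and is described in Section 2.

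The lower bounds are stated in Section 3. Theorem 1 is the main result and covers all distortions, Corollary 1 extends it to every family of irreducible noncompact symmetric spaces of unbounded rank, and Theorem 2 gives a nearly linear bound for distortion below $\sqrt2$. In Section 4 we allow arbitrary summaries of the data in place of embeddings, and Theorem 3 shows that the exponent $1/D^2$ is then of the optimal order. Proofs are collected in the Appendix.

## 2. Configurations of covariance matrices

### 2.1 Preliminaries

Let $\mathcal P_n$ be the manifold of real positive definite $n\times n$ matrices, with distance
$$d(A,B)=\|\log(A^{-1/2}BA^{-1/2})\|_F ;$$
see Bhatia (2007). It is a *Hadamard manifold*, that is, complete, simply connected and of nonpositive sectional curvature. If $\sigma_i$ denotes the singular values and $Q,Q'$ are invertible, then
$$d(QQ^T,Q'Q'^T)=2\Big\{\sum_{i=1}^n\log^2\sigma_i(Q^{-1}Q')\Big\}^{1/2}. \tag{1}$$
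The map $A\mapsto\operatorname{diag}(A,1)$ embeds $\mathcal P_n$ isometrically into $\mathcal P_{n+1}$.

A map $f$ from a metric space into another has *distortion at most $D$* if there is $\tau>0$ such that
$$\tau\, d(x,y)\le d(f(x),f(y))\le D\tau\, d(x,y)\quad\text{for all }x,y.$$
Our targets are the symmetric spaces that are Hadamard manifolds, which we call *nonpositively curved symmetric spaces*. They include Euclidean spaces, hyperbolic spaces, the $\mathcal P_k$, and their products with arbitrary scalings of the factors.

For weights $w_1,\dots,w_q>0$, equip $\mathcal P_k^q$ with the distance
$$d_w(B,B')^2=\sum_{a=1}^q w_a^2\,d(B^a,B'^a)^2 .$$
A nonpositively curved symmetric space is a product of lines and irreducible spaces $G/K$ of noncompact type. Through the adjoint representation, each $G/K$ is up to scaling a totally geodesic submanifold of $\mathcal P_{\dim G}$ (Eberlein 1996, Section 2.6). If $\dim G/K\le k$, then $\dim G\le k(k+1)/2\le k^2$. Consequently,
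$$\text{every such space of dimension at most }k\text{ embeds isometrically into some }(\mathcal P_{k^2}^{\,k},d_w). \tag{2}$$

Throughout, $|\cdot|$ is the Euclidean norm or the cardinality, and $c,C$ are positive universal constants that may change between appearances.

### 2.2 Matrices generated by a graph

Consider a finite graph with vertex set $V$ and edge set $F$, a finite index set $I$, and functions $h_i:V\to[0,1]$ for $i\in I$. Write $h(z)=(h_i(z))_{i\in I}$ and
$$\Lambda_{ij}=\{z\in V: h_i(z)>0,\ h_j(z)>0\},\qquad i,j\in I.$$
For each ordered pair $(i,j)$ and each connected component $K$ of the subgraph induced on $\Lambda_{ij}$, take a real number $\xi_{ijK}$. Define an $I\times I$ matrix $M_z$ by
$$(M_z)_{ij}=\begin{cases}\xi_{ijK},& z\in K,\\ 0,& z\notin\Lambda_{ij}.\end{cases}$$

For $t>1$ and $h\in[0,1]^I$, let $t^h$ be the diagonal matrix with entries $t^{h_i}$, and set
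$$Q(h,M)=\begin{pmatrix}\mathrm{Id}&t^{-1}M\\0&\mathrm{Id}\end{pmatrix}\begin{pmatrix}t^{-h}&0\\0&t^{h}\end{pmatrix},\qquad A(h,M)=Q(h,M)Q(h,M)^T .$$
The matrix attached to the vertex $z$ is $A_z=A(h(z),M_z)\in\mathcal P_{2|I|}$. It has determinant one.

Call an ordered pair $(x,y)$ of vertices *$s$-separated* if there are distinct indices $i_1,\dots,i_s$ and distinct indices $j_1,\dots,j_s$ such that, for each $a=1,\dots,s$:

- (S1) $h_{i_a}(x)=h_{j_a}(x)=h_{j_a}(y)=1$.
- (S2) No path in $F$ joins $x$ to $y$ within $\Lambda_{i_aj_a}$.

**Proposition 1.** *The numbers $\xi_{ijK}$ can be chosen, independently of $t$, so that as $t\to\infty$,*
$$d(A_x,A_y)\le4|h(x)-h(y)|\log t+O(1)\qquad\text{if }\{x,y\}\in F, \tag{3}$$
$$d(A_x,A_y)\ge2\sqrt s\,\log t-O(1)\qquad\text{if }(x,y)\text{ is }s\text{-separated}. \tag{4}$$

The length of an edge is thus controlled by the Euclidean vector $h$ alone. A pair that is not an edge can be far apart even when its two values of $h$ are close.

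### 2.3 A graph on the discrete cube

To use Proposition 1 we need many short edges, each of which is the only connection between its endpoints within a large cap. Let $V=\{-1,1\}^L$ and
$$\mathcal C_x=\{z\in V:\langle x,z\rangle>L/2\}.$$

**Proposition 2.** *Let $0<\epsilon\le1/2$, and suppose that $\lambda=e^{-\epsilon L/8}\le1/6$. There is a set $E$ of at least $2^L/(8\lambda)$ pairs of points of $V$ such that each $e\in E$ can be written as $e=\{x,y\}$, where*

- (E1) *$x$ and $y$ differ in at most $4\epsilon L$ coordinates;*
- (E2) *no path in $E\setminus\{e\}$ joins $x$ to $y$ within $\mathcal C_x$.*

We will take the $h_i$ to be truncated linear functions on the cube. Their coefficient vectors are chosen so that many of the sets $\Lambda_{ij}$ lie in $\mathcal C_x$. This gives the following result.

**Proposition 3.** *There is a universal $L_0$ with the following property. Let $\Gamma\ge1$, $\epsilon=(1000\Gamma)^{-2}$ and $L\ge L_0$, and let $\lambda\le1/6$ and $E$ be as in Proposition 2. There are $n\le e^{CL\log L}$ and $r>0$ such that, for every $F\subset E$, some matrices $A_z\in\mathcal P_n$, $z\in V$, of determinant one satisfy*
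$$d(A_x,A_y)\le r\ \text{ for }\{x,y\}\in F,\qquad d(A_x,A_y)>\Gamma r\ \text{ for }\{x,y\}\in E\setminus F. \tag{5}$$

## 3. Lower bounds for dimension reduction

We first bound the number of patterns available in a small target. Let $E$ be a set of $N\Delta$ pairs in an $N$-point set $V$, and let $q,k,p$ be positive integers. Call $F\subset E$ *$(q,k,p)$-realizable* if there are weights $w$ and points $B_z\in\mathcal P_k^q$, $z\in V$, with
$$d_w(B_x,B_y)\le1\ \text{ on }F,\qquad d_w(B_x,B_y)\ge1+1/p\ \text{ on }E\setminus F .$$

**Proposition 4.** *If $q\le k$ and $N\ge4p$, then the number of $(q,k,p)$-realizable subsets of $E$ is at most*
$$\{100k(1+8p\Delta)\}^{2Nqk^2}. \tag{6}$$

Comparing (6) with the $2^{|E|}$ patterns of Proposition 3 gives the main result.

**Theorem 1.** *For every $D\ge1$ and $N\ge16$ there is a set of $N$ matrices of determinant one in $\mathcal P_n$, with $n\le N^{C\log\log N}$, such that every nonpositively curved symmetric space $\mathcal M$ into which this set embeds with distortion at most $D$ satisfies*
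$$\dim\mathcal M\ge cN^{c/D^2}. \tag{7}$$

**Remark 1.** The map in Theorem 1 is arbitrary. The bound therefore applies to the projections $A\mapsto U^TAU$, to tangent space coordinates at any base point followed by principal component analysis, and to log-Euclidean representations (Arsigny et al. 2007). Since $n\le N^{C\log\log N}$, it also excludes a target dimension that is polylogarithmic in both $N$ and $n$.

The data in Theorem 1 lie in $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$, which is contained in every irreducible noncompact symmetric space of large enough rank.

**Corollary 1.** *In every family of irreducible symmetric spaces of noncompact type with unbounded rank, and for all $D\ge1$ and $N\ge16$, some member has an $N$-point subset for which the conclusion (7) holds.*

For small distortion the exponent can be raised to one. Recall that $N$ Euclidean points trivially fit into dimension $N-1$.

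**Theorem 2.** *For $1\le D<\sqrt2$ there is $c_D>0$ with the following property. For every $N\ge2$ there are $N$ positive definite matrices that embed into $\mathcal P_k$ with distortion at most $D$ only if*
$$\dim\mathcal P_k=k(k+1)/2\ge c_D\,N/\log N .$$

**Remark 2.** The matrices in Theorem 1 have widely spread eigenvalues, and some spread is necessary. On the set $\{a\,\mathrm{Id}\preceq A\preceq b\,\mathrm{Id}\}$, the distance $d$ is equivalent to the Frobenius distance up to the factor $b/a$. There the Euclidean lemma gives dimension $O(\log N)$ at distortion $2b/a$.

## 4. Compression of distances

One may give up embeddings and store an arbitrary summary of the sample. Let $b(N,D)$ be the smallest $b$ for which there is a scheme of the following kind. Given any $n$, any $A_1,\dots,A_N\in\mathcal P_n$ and any $r>0$, the scheme stores $b$ bits. From these bits and a query $(x,y)$, it must answer "near" if $d(A_x,A_y)\le r$ and "far" if $d(A_x,A_y)>Dr$. For Euclidean data and fixed $D>1$, $O(N\log N)$ bits suffice (Kushilevitz et al. 2000).

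Our upper bound comes from a covering result. Covers of this type were obtained for Euclidean space by Har-Peled et al. (2013) through hashing. On a manifold we use instead the spectral inequality of Wang (1998) and Izeki and Nayatani (2005), which follows by mapping the data to the tangent space at their Fréchet mean.

**Proposition 5.** *Let $N\ge2$ points in a Hadamard manifold be given, with $r>0$ and $D\ge4$. There are subsets of these points, each of diameter at most $Dr$ and with total cardinality at most $CN^{1+32/D^2}\log N$, such that every pair at distance at most $r$ lies in one of the subsets.*

**Theorem 3.** *For all $N\ge2$ and $D\ge1$,*
$$cN^{1+c/D^2}\le b(N,D)\le CN^{1+32/D^2}\log^2N .$$

**Remark 3.** Theorem 3 shows that the number of independently adjustable pairs in Proposition 3 is optimal, apart from the constant in the exponent and logarithmic factors. It does not provide an embedding, and we do not claim that the exponent in (7) is optimal for the dimension.

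## Appendix: Proofs

*Proof of Proposition 1.* Direct multiplication gives
$$Q(h,M)^{-1}Q(h',M')=\begin{pmatrix}t^{h-h'}&R\\0&t^{h'-h}\end{pmatrix},\qquad R_{ij}=t^{h_i+h'_j-1}(M'-M)_{ij}. \tag{8}$$

Proof of (3): Let $\{x,y\}\in F$, and let $h^-$ be the coordinatewise minimum of $h(x)$ and $h(y)$. By (1) and (8),
$$d\big(A(h(z),M_z),A(h^-,M_z)\big)=2\sqrt2\,|h(z)-h^-|\log t,\qquad z=x,y .$$
Since $|h(x)-h^-|^2+|h(y)-h^-|^2=|h(x)-h(y)|^2$, these two distances sum to at most $4|h(x)-h(y)|\log t$.

It remains to bound $d(A(h^-,M_x),A(h^-,M_y))$. If $x$ and $y$ both lie in $\Lambda_{ij}$, they lie in the same component, and $(M_y-M_x)_{ij}=0$. Otherwise $h^-_i=0$ or $h^-_j=0$, so that $h^-_i+h^-_j\le1$. By (8), the matrix $Q(h^-,M_x)^{-1}Q(h^-,M_y)$ and its inverse stay bounded as $t\to\infty$. The remaining distance is therefore $O(1)$, for any fixed choice of the $\xi_{ijK}$.

Proof of (4): Let $(x,y)$ be $s$-separated, and put
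$$H=\big((M_y-M_x)_{i_aj_b}\big)_{a,b=1}^s .$$
Regard the $\xi_{ijK}$ as variables. By (S1), $x\in\Lambda_{i_aj_a}$, and by (S2), $y$ is not in the component of $x$. Each diagonal entry of $H$ is thus a nonzero linear form. Different entries of $H$ involve disjoint sets of variables. Setting the variables of the off-diagonal entries to zero shows that $\det H$ is a nonzero polynomial.

Only finitely many such determinants occur, so we can fix the $\xi_{ijK}$ so that none vanishes. By (S1) and (8), $tH$ is a submatrix of $Q(h(x),M_x)^{-1}Q(h(y),M_y)$. The latter therefore has at least $s$ singular values of size at least $t\,\sigma_{\min}(H)$, and (4) follows from (1). ∎

*Proof of Proposition 2.* Let $T(x,y)$ be the probability of obtaining $y$ from $x$ by flipping each coordinate independently with probability $\epsilon$. The matrix $T$ is symmetric and positive semidefinite, and
$$T(x,y)\le(1-\epsilon)^L\le\lambda .$$

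With respect to the uniform probability measure on $V$, the hypercontractive inequality (Bonami 1970; O'Donnell 2014, Chapter 9) states that
$$\langle f,Tf\rangle\le\|f\|_{2-2\epsilon}^2 .$$
By Hoeffding's inequality, $\mathcal C_x$ has measure at most $e^{-L/8}$. For $f$ supported on $\mathcal C_x$, Hölder's inequality now gives
$$\langle f,Tf\rangle\le(e^{-L/8})^{\epsilon/(1-\epsilon)}\|f\|_2^2\le\lambda\|f\|_2^2 .$$
Hence the principal submatrix $T_x$ of $T$ indexed by $\mathcal C_x$ has operator norm at most $\lambda$.

Form a random graph by including each pair $\{x,y\}$, $x\ne y$, independently with probability $T(x,y)/(2\lambda)$. Call an ordered pair $(x,y)$ *good* if it is an edge, satisfies (E1), and no other path joins $x$ to $y$ within $\mathcal C_x$.

Fix $x$. By Markov's inequality, the expected number of neighbors of $x$ that satisfy (E1) is at least $(3/4-\lambda)/(2\lambda)$. Each such neighbor that is not good is the last vertex of an oriented simple cycle that starts at $x$ and stays in $\mathcal C_x$. The expected number of these cycles is at most
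$$\sum_{l\ge3}(2\lambda)^{-l}\,T_x^l(x,x)\le\sum_{l\ge3}2^{-l}=\frac14 .$$
The expected number of good pairs $(x,y)$ with this $x$ is therefore at least
$$\frac{3}{8\lambda}-\frac34\ge\frac1{4\lambda}.$$
Some realization thus has at least $2^L/(4\lambda)$ good ordered pairs. Let $E$ be the set of its edges that have a good orientation. ∎

*Proof of Proposition 3.* We specify the functions $h_i$ and then check the two cases of Proposition 1.

For $u\in\mathbb Z^L$, put
$$\omega(u)=\exp\Big(2L-\frac{|u|^2}{2L}\Big),\qquad W=\sum_{u\in\mathbb Z^L}\omega(u)\le e^{2L}\big(1+\sqrt{2\pi L}\big)^L .$$
Let $(u_i)_{i\in I}$ be a list in which each $u$ occurs $m(u)=\lfloor\omega(u)\rfloor$ times. Then $n=2|I|\le2W\le e^{CL\log L}$. Define
$$h_i(z)=\varphi\big(\langle u_i,z\rangle/L\big),\qquad\varphi(a)=\min\{1,\max(0,12a-3)\}.$$
The function $\varphi$ is 12-Lipschitz, vanishes exactly on $(-\infty,1/4]$, and equals one on $[1/3,\infty)$.

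Let $U$ be a random vector with $\Pr(U=u)=\omega(u)/W$. Its coordinates are independent, identically distributed and symmetric. By convergence of Riemann sums, the second and fourth moments of $U_1/\sqrt L$ tend to 1 and 3 as $L\to\infty$.

The law of $\langle U,x\rangle/L$ does not depend on $x\in V$, and by Lyapunov's theorem it tends to the standard normal law. The limit gives mass more than $0.056$ to $[1/2,2/3]$. By Chebyshev's inequality, $\Pr(|U|^2>4L^2)\to0$. We may therefore choose $L_0\ge2$ so that, for $L\ge L_0$ and all $x\in V$,
$$\mathbb E\,U_1^2\le2L,\qquad\Pr\Big(\frac L2\le\langle U,x\rangle\le\frac{2L}3,\ |U|^2\le4L^2\Big)\ge0.055 . \tag{9}$$
For $\{x,y\}\in E$, (E1) gives $|x-y|^2\le16\epsilon L$, and hence
$$\mathbb E\,\langle U,x-y\rangle^2\le32\epsilon L^2 . \tag{10}$$

Now fix $F\subset E$ and apply Proposition 1 to the graph $(V,F)$.

Pairs in $F$: Since $m(u)\le\omega(u)$, (10) implies
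$$|h(x)-h(y)|^2\le144\cdot32\,\epsilon W\le68^2\epsilon W .$$
By (3) and the choice of $\epsilon$,
$$d(A_x,A_y)\le0.272\,\Gamma^{-1}\sqrt W\log t+O(1). \tag{11}$$

Pairs in $E\setminus F$: Write the pair as $\{x,y\}$, ordered as in (E2). Let $\mathcal U$ be the set of $u\in\mathbb Z^L$ with
$$\frac L2\le\langle u,x\rangle\le\frac{2L}3,\qquad|\langle u,x-y\rangle|\le\frac L6,\qquad|u|^2\le4L^2 .$$
By (9), (10) and Chebyshev's inequality,
$$\Pr(U\in\mathcal U)\ge0.055-1152\epsilon\ge0.05 .$$
On $\mathcal U$ we have $\omega(u)\ge1$, and so $m(u)\ge\omega(u)/2$. Therefore
$$s:=\sum_{u\in\mathcal U}m(u)\ge W/40 .$$

Let $j_1,\dots,j_s$ be the indices with $u_{j_a}\in\mathcal U$. For $u\in\mathcal U$,
$$|x-u|^2=|u|^2-2\langle u,x\rangle+L\le|u|^2,$$
so that $m(x-u)\ge m(u)$. As $u\mapsto x-u$ is injective, there are distinct indices $i_1,\dots,i_s$ with
$$u_{i_a}+u_{j_a}=x .$$
The inner products $\langle u_{i_a},x\rangle$, $\langle u_{j_a},x\rangle$ and $\langle u_{j_a},y\rangle$ are all at least $L/3$, which gives (S1). If $z\in\Lambda_{i_aj_a}$, then
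$$\langle x,z\rangle=\langle u_{i_a},z\rangle+\langle u_{j_a},z\rangle>L/2 .$$
Thus $\Lambda_{i_aj_a}\subset\mathcal C_x$, and (S2) follows from (E2). By (4),
$$d(A_x,A_y)\ge2\sqrt{W/40}\,\log t-O(1)\ge0.316\sqrt W\log t-O(1). \tag{12}$$

There are finitely many sets $F$. By (11) and (12), one sufficiently large $t$ gives (5) for all of them, with $r=0.3\,\Gamma^{-1}\sqrt W\log t$. ∎

*Proof of Proposition 4.* We use Warren's (1968) theorem in the form of Matoušek (2002, Theorem 6.2.1). If $m\ge\nu\ge2$, then $m$ real polynomials of degree at most $\delta$ in $\nu$ variables take at most $(50\delta m/\nu)^\nu$ sign patterns in $\{-,0,+\}^m$.

Order each pair of $E$ arbitrarily. Given a realization $(w,B)$ of $F$, define the thresholds
$$\tau_{aj}=\exp\Big(\frac{j}{pk\,w_a}\Big),\qquad1\le a\le q,\quad-pk-1\le j\le pk .$$
For $(x,y)\in E$, let $\ell_{a1}\ge\dots\ge\ell_{ak}$ be the logarithms of the eigenvalues of $(B_x^a)^{-1}B_y^a$, multiplied by $w_a$. Then
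$$d_w(B_x,B_y)^2=\sum_{a,i}\ell_{ai}^2 .$$

By Sylvester's law of inertia, the number of $i$ with $\ell_{ai}>j/(pk)$ equals the number of positive eigenvalues of $B_y^a-\tau_{aj}B_x^a$. Descartes' rule of signs is exact for polynomials whose roots are all real. This number is therefore determined by the signs of the $k$ nonleading coefficients of the characteristic polynomial of that matrix.

Treat the matrix entries and the $\tau_{aj}$ as variables. Their number is
$$\nu=Nqk(k+1)/2+q(2pk+2),\qquad\text{so that}\quad Nqk^2/2\le\nu\le2Nqk^2 .$$
The coefficients in question are polynomials of degree at most $2k$ in these variables. Over all pairs of $E$ and all $a,j$, there are at most $4pqk^2N\Delta\le8p\Delta\nu$ of them. After adding $\nu$ constant polynomials to the list, Warren's theorem bounds the number of sign patterns by (6).

It remains to show that the sign pattern determines $F$. Suppose that realizations of $F$ and $F'$ have the same pattern, and consider a pair in $F$. Its numbers $\ell_{ai}$ lie in $[-1,1]$. Each of them therefore lies in an interval
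$$\Big(\frac{j-1}{pk},\frac{j}{pk}\Big],\qquad|j|\le pk,$$
and the corresponding number $\ell'_{ai}$ of the second realization lies in the same interval. There are $qk\le k^2$ such numbers, so $|\ell'-\ell|<1/p$. The distance of the pair in the second realization is thus less than $1+1/p$, and the pair belongs to $F'$. By symmetry, $F=F'$. ∎

*Proof of Theorem 1.* Take $\Gamma=2D$ and $L=\lfloor\log_2N\rfloor$, with $\epsilon$ and $\lambda$ as in Proposition 3. Since $N\le4^L$, we have $\lambda^{-1}\ge N^{\epsilon/12}$.

If $L<L_0$ or $\lambda>1/6$, then $N^{\epsilon/12}$ is bounded by a universal constant. In that case (7) follows from $\dim\mathcal M\ge1$, for any $N$ matrices of determinant one in $\mathcal P_2$.

Otherwise let $E$ be as in Proposition 3, and put
$$\Delta=|E|/2^L\ge N^{\epsilon/12}/8 .$$
For $k,\Delta\ge1$,
$$2k^5\log_2\{100k^2(1+8\Delta)\}\le Ck^6\Delta^{1/2}. \tag{13}$$
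Set $k=\lfloor c_0\Delta^{1/12}\rfloor$, where $c_0\le1$ is a universal constant small enough that the right side of (13) is less than $\Delta$. If $k=0$, then (7) again follows from $\dim\mathcal M\ge1$.

If $k\ge1$, Proposition 4 and (13) show that fewer than $2^{|E|}$ subsets of $E$ are $(k,k^2,1)$-realizable. Choose a set $F$ that is not, and take the matrices that Proposition 3 provides for it. Suppose that they embed with distortion at most $D$ into a nonpositively curved symmetric space of dimension at most $k$. By (2), they then embed with the same distortion into some $(\mathcal P_{k^2}^{\,k},d_w)$. Rescale the weights so that $D\tau r=1$, where $\tau$ is the scaling factor of the embedding. By (5), the image distances are at most 1 on $F$ and greater than 2 on $E\setminus F$, which is a contradiction.

Hence $\dim\mathcal M\ge k+1>c_0\Delta^{1/12}$, which gives (7). Adding further matrices of determinant one brings the size of the set to $N$. Finally, $n\le e^{CL\log L}\le N^{C\log\log N}$. ∎

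*Proof of Corollary 1.* By the classification of symmetric spaces (Helgason 1978, Chapter X), an irreducible space of noncompact type and rank at least $\max(n,9)$ belongs to a classical series. Its isometry group then contains, up to covering, the standard copy of $\mathrm{SL}_n(\mathbb R)$, which is stable under a Cartan involution. The corresponding orbit is totally geodesic. Since $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$ is irreducible, the orbit is isometric to it up to scaling. Totally geodesic complete connected submanifolds of a Hadamard manifold are convex, so the set from Theorem 1 embeds with distortion one. ∎

*Proof of Theorem 2.* We use the standard spin representation of prescribed commutation signs. Anticommuting matrices were also used by Regev and Vidick (2020) for the nuclear norm.

Let $E$ consist of all pairs in $\{1,\dots,N\}$, and let $F\subset E$. On the space of real functions on $\mathbb Z_2^N$, which has dimension $n=2^N$, define
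$$(X_xf)(z)=(-1)^{\sum_{y<x,\ \{x,y\}\notin F}z_y}\,f(z+e_x).$$
Each $X_x$ is a symmetric involution. For $x\ne y$ we have $\operatorname{tr}X_xX_y=0$, and the two operators commute if $\{x,y\}\in F$ and anticommute otherwise. Put $A_x=\exp(tX_x)$.

In the commuting case,
$$d(A_x,A_y)=t\|X_x-X_y\|_F=t\sqrt{2n}.$$
In the anticommuting case, the space splits into the orthogonal invariant planes $\operatorname{span}(v,X_yv)$, where $v$ runs through an orthonormal basis of the $+1$ eigenspace of $X_x$. On each plane, $A_x^{-1}A_y$ has determinant one and trace $2\cosh^2t$. Therefore
$$d(A_x,A_y)=\sqrt n\,\operatorname{arcosh}(\cosh^2t)=\sqrt n\,\{2t+O(1)\}.$$
The ratio of the two distances tends to $\sqrt2$ as $t\to\infty$.

Fix an integer $p$ with $(1+1/p)D<\sqrt2$, and take $t$ large. An embedding of the $A_x$ into $\mathcal P_k$ with distortion at most $D$ then makes $F$ $(1,k,p)$-realizable. Here $\Delta=(N-1)/2$. For $N$ large in terms of $D$, and $k=\lfloor c'_D(N/\log N)^{1/2}\rfloor$ with $c'_D$ small, the bound (6) is less than $2^{N\Delta}$. Some $F$ is therefore not realizable, and its matrices do not embed into $\mathcal P_k$ or any smaller $\mathcal P_{k'}$. The remaining values of $N$ are covered by decreasing $c_D$. ∎

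*Proof of Proposition 5.* Put $\beta=16/D^2\le1$ and $\kappa=N^{-2\beta}/25$. Consider a nonempty graph on some of the points, without isolated vertices, whose edges have length at most $r$. We first show that there is a nonempty set $S'$ of vertices with
$$\operatorname{diam}S'\le Dr,\qquad\text{each }x\in S'\text{ has more than }\kappa\deg(x)\text{ neighbors in }S'. \tag{14}$$

Let $J_{xy}=\{\deg(x)\deg(y)\}^{-1/2}$ for adjacent $x,y$, and $J_{xy}=0$ otherwise. Write $\rho(S)$ for the largest eigenvalue of the principal submatrix $J_S$. For the whole vertex set, $\rho=1$. Choose a nonempty $S$ that maximizes $\rho(S)|S|^{-\beta}$. Then $\rho(S)\ge N^{-\beta}$. The set $S$ is connected, since otherwise one of its components would have a larger value. Let $\psi>0$ be the unit Perron vector of $J_S$.

An eigenvector $f$ for the second eigenvalue $\rho_2$ of $J_S$ is orthogonal to $\psi$ and so takes both signs. We may assume that its positive part $f_+$ has support $S_+$ with $|S_+|\le|S|/2$. As
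$$f_+^TJ_Sf_+\ge f_+^TJ_Sf=\rho_2|f_+|^2,$$
the choice of $S$ gives
$$\rho_2\le\rho(S_+)\le2^{-\beta}\rho(S).$$
Consider the Markov chain on $S$ with transition probabilities $J_{xy}\psi_y/\{\rho(S)\psi_x\}$. It is reversible with stationary law $\pi_x=\psi_x^2$, and its spectral gap is at least $1-2^{-\beta}\ge\beta/2$. Let $(Y_0,Y_1)$ be one stationary step.

Let $\mu$ be the Fréchet mean of $\pi$, and let $v_x=\log_\mu x$ be the Riemannian logarithm of $x$ at $\mu$. The first order condition for $\mu$ is $\sum_x\pi_xv_x=0$ (Karcher 1977). On a Hadamard manifold, $|v_x|=d(\mu,x)$ and $|v_x-v_y|\le d(x,y)$. The Poincaré inequality of the chain, applied in the tangent space, yields
$$\sum_x\pi_x\,d(\mu,x)^2\le\beta^{-1}\,\mathbb E|v_{Y_0}-v_{Y_1}|^2\le r^2/\beta .$$
Hence the set
$$S_0=\{x\in S:d(\mu,x)\le2r/\sqrt\beta\}$$
has $\pi(S_0)\ge3/4$ and diameter at most $Dr$. Both $Y_0$ and $Y_1$ lie in $S_0$ with probability at least $1/2$. This means that $\sum_{x,y\in S_0}\psi_xJ_{xy}\psi_y\ge\rho(S)/2$, and so
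$$\rho(S_0)\ge N^{-\beta}/2. \tag{15}$$

Now delete from $S_0$, one at a time, any vertex $x$ that has at most $\kappa\deg(x)$ remaining neighbors. Suppose that all vertices are deleted, and orient each edge within $S_0$ away from the endpoint deleted first. For every $f$ on $S_0$, the Cauchy–Schwarz inequality gives
$$f^TJ_{S_0}f\le2\Big(\sum_{x\to y}\frac{f_x^2}{\deg(x)}\Big)^{1/2}\Big(\sum_{x\to y}\frac{f_y^2}{\deg(y)}\Big)^{1/2}\le2\sqrt\kappa\,|f|^2 .$$
Since $2\sqrt\kappa=0.4N^{-\beta}$, this contradicts (15). The vertices that remain therefore form a set $S'$ as in (14).

We construct the cover greedily. Suppose that $m\ge1$ pairs at distance at most $r$ are still uncovered. Repeatedly deleting vertices of degree less than $m/N$ from the graph of these pairs leaves a nonempty subgraph with minimum degree at least $m/N$. By (14), there is a set $S'$ of diameter at most $Dr$ that covers at least $\kappa m|S'|/(2N)$ of the uncovered pairs.

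After sets of total cardinality $\Sigma$ have been chosen, at most $N^2\exp\{-\kappa\Sigma/(2N)\}$ pairs remain uncovered. The process therefore ends with
$$\Sigma\le4\kappa^{-1}N\log N+N\le CN^{1+32/D^2}\log N. \qquad ∎$$

*Proof of Theorem 3.* For $D\ge4$, store the sets of Proposition 5 as lists of indices, at a cost of $O(\log N)$ bits per entry. Answer "near" exactly when $x=y$ or the two indices share a list. For $D<4$, storing one bit per pair meets the upper bound.

For the lower bound, take $\Gamma=D$ and $L=\lfloor\log_2N\rfloor$ in Proposition 3, and add arbitrary matrices to reach $N$ points. By (5), different sets $F$ require different summaries. Hence
$$b(N,D)\ge|E|\ge N^{1+\epsilon/12}/16 .$$
If $L<L_0$ or $\lambda>1/6$, then $N^{\epsilon/12}$ is bounded by a universal constant. In that case it suffices to note that $b(N,D)\ge\lfloor N/2\rfloor$, because disjoint pairs can be made near or far independently. ∎
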